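\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\codim}{codim}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\TT{\mathbb{T}}
\newcommand\OO{\mathcal{O}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fm{\mathfrak{m}}
\newcommand\ft{\mathfrak{t}}
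\newcommand\ad{\mathrm{ad}}

\title[Quintic threefolds with good reduction]{The Shafarevich conjecture for quintic threefolds with semisimple cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that only finitely many smooth quintic threefolds over a number field have semisimple cohomology and good reduction outside a given finite set of places. No subset of the moduli space is excluded. The proof applies to other Hodge structures of Calabi--Yau threefold type. As an application, the Tate conjecture implies the Shafarevich conjecture for quintic and octic surfaces, quintic threefolds, quartic fourfolds, and cubic sixfolds and sevenfolds. We combine the theorem of Faltings with the method of Lawrence and Venkatesh, and use the rank of the Yukawa coupling to rule out the monodromy groups that escape both.
\end{abstract}

\maketitle

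\section{Introduction}

Over a number field, only finitely many curves of given genus $g\geq 2$, or principally polarised abelian varieties of given dimension, or polarised K3 surfaces of given degree, have good reduction outside a given finite set of places \cite{Fal83,And96}. Javanpeykar and Loughran conjectured the same for smooth hypersurfaces of degree $d\geq 3$ and dimension $n$ \cite{JL1}, and studied the relevant moduli stacks in \cite{JL2}. This \emph{Shafarevich conjecture} is known for $n=1$ and for
\[(d,n)=(3,2),\ (4,2),\ (6,2),\ (3,3),\ (4,3),\ (3,4),\ (3,5);\]
see \cite{Scholl,And96,JL1,JL3}. In each of these cases one attaches to the hypersurface a finite \'etale scheme or an abelian variety.

This paper treats the next cases, where the Hodge structure has weight three and does not in general come from an abelian variety. We say that a smooth projective $n$-fold $X$ over a number field $K$ has \emph{semisimple cohomology} if the representation $\mathrm H^n(X_{\bar K},\QQ_p)$ of $\Gal(\bar K/K)$ is semisimple for every prime $p$. The Grothendieck--Serre conjecture predicts that this always holds.

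\begin{theorem}\label{thm:quintic}
Let $K$ be a number field and let $S$ be a finite set of places of $K$. Up to linear isomorphism, there are only finitely many smooth quintic threefolds over $K$ with good reduction outside $S$ and semisimple cohomology. The same holds for smooth cubic sevenfolds.
\end{theorem}

In even dimension we pass to a cyclic cover, as is done for sextic surfaces in \cite{JL3}.

\begin{theorem}\label{thm:even}
Let $(d,n,e)$ be one of $(5,2,5)$, $(8,2,2)$, $(4,4,2)$, $(3,6,3)$. Up to linear isomorphism, there are only finitely many smooth hypersurfaces $X\subset\PP^{n+1}_K$ of degree $d$ with good reduction outside $S$ such that the $e$-fold cyclic cover of $\PP^{n+1}_K$ branched along $X$ has semisimple cohomology.
\end{theorem}

Moonen has shown that in characteristic zero the Tate conjecture on algebraic cycles implies the Grothendieck--Serre conjecture \cite{Moonen}. We therefore obtain the following.

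\begin{corollary}\label{cor:tate}
The Grothendieck--Serre conjecture, and hence the Tate conjecture, implies the Shafarevich conjecture for
\[(d,n)=(5,2),\ (8,2),\ (5,3),\ (4,4),\ (3,6),\ (3,7).\]
\end{corollary}

These cases were previously known to follow from the Lang--Vojta conjecture \cite{JL1}. We have not been able to remove the semisimplicity hypothesis, so we do not prove them unconditionally.

Both theorems come from a statement about arbitrary families. Let $V$ be a variation of Hodge structure which, after a Tate twist, has weight three and Hodge numbers $(1,h,h,1)$. An element $v$ in the image of the differential of the period map gives maps $V^{p,q}\to V^{p-1,q+1}$. We call the rank of $v\colon V^{2,1}\to V^{1,2}$ the \emph{Yukawa rank} of $v$.

\begin{theorem}\label{thm:main}
Let $B$ be a smooth quasi-projective $\OO_{K,S}$-scheme and let $\pi\colon\mathcal X\to B$ be smooth and projective of odd relative dimension $n$. Suppose that $V=R^n\pi_*\QQ$ has Hodge numbers $(1,h,h,1)$ after a Tate twist. Suppose also that every non-zero element in the image of the differential of the period map is non-zero on $V^{3,0}$ and has Yukawa rank at least $19$. Let $\Sigma\subset B(\OO_{K,S})$ be the set of points whose fibre has semisimple cohomology. Then the period map is constant on every irreducible component of the Zariski closure of $\Sigma$ in $B_K$.
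\end{theorem}

The closest earlier work is that of Lawrence and Venkatesh \cite{LV}, whose $p$-adic method we use. They show, with no semisimplicity hypothesis, that hypersurfaces over $\QQ$ with good reduction outside $S$ are not Zariski dense in moduli when $n$ and $d$ are very large; see \cite{Ji} for explicit bounds. Baldi, Klingler and Ullmo deduce finiteness outside a closed subset which is independent of $S$ \cite{BKU2}. To obtain finiteness everywhere, one has to treat every subvariety of the moduli space. Lawrence and Sawin achieve this for hypersurfaces in abelian varieties \cite{LS}, where twisting by characters of the fundamental group produces big monodromy on subvarieties. Projective space has no such characters.

We therefore allow the monodromy to be small, and go through all its possibilities. Those of abelian type are handled by Faltings's theorem. For most of the others we apply the method of \cite{LV} at a prime where Serre's Frobenius torus is maximal. What remains are certain groups of types $A$, $D_4$, $D_5$, $D_6$, $E_6$ and $E_7$, and each of them produces a tangent vector of Yukawa rank at most $18$. For our hypersurfaces the Yukawa rank is at least $19$. This last bound uses the recent proof of the Eisenbud--Green--Harris conjecture \cite{EGH}; Theorem \ref{thm:main} does not.

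\begin{con}
Number fields are subfields of $\CC$. A smooth hypersurface over $K$ has \emph{good reduction} at a finite place if it is linearly isomorphic to the generic fibre of a smooth hypersurface over the local ring of that place. Semisimplicity of cohomology is insensitive to finite extensions of $K$. In particular, the choice of cyclic cover in Theorem \ref{thm:even} does not matter.
\end{con}

\section{Families with dense integral points}\label{sec:setup}

In this section and the next, $Y$ is a smooth quasi-projective $\OO_{K,S}$-scheme with geometrically connected generic fibre, $\pi\colon\mathcal X\to Y$ is smooth and projective of relative dimension $n$, and $V=R^n\pi_*\QQ$. We make two assumptions:
\begin{itemize}
\item there is a Zariski dense set $\Sigma\subset Y(\OO_{K,S})$ of points whose fibres have semisimple cohomology;
\item the generic rank $\delta$ of the period map is positive.
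\end{itemize}
We may enlarge $K$ and $S$. By the Chevalley--Weil theorem we may also replace $Y$ by a geometrically connected finite \'etale cover. So we assume that the monodromy of $V$ lies in a neat congruence subgroup and has connected Zariski closure $G$.

The $\QQ$-group $G$ is semisimple, and it is normal in the generic Mumford--Tate group \cite{Del71,And92}. Put $\fg=\mathrm{Lie}\,G_\CC$. The Hodge decomposition at a point of $Y(\CC)$ induces a grading $\fg=\bigoplus\fg^i$, given by the eigenspaces of an element $E\in\fg$. The conjugacy class of $E$ does not depend on the point. If $E$ is taken to be dominant, then
\begin{equation}\label{eqn:robles}
\alpha(E)\in\{0,1\}\quad\text{for every simple root }\alpha\text{ of }\fg;
\end{equation}
see \cite[\S3]{Robles} and \cite[\S7]{BKU}. At a general point, the image of the differential of the period map is an abelian subalgebra $\fa\subset\fg^{-1}$ of dimension $\delta$.

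We call a simple factor of $\fg$ \emph{active} if $E$ has non-zero component in it. A $\QQ$-simple factor of $G^{\ad}$ whose Lie algebra lies in degrees $-1,0,1$ defines a connected Shimura datum. By Deligne's classification \cite[2.3.7--2.3.10]{Del79}, this datum is of \emph{abelian type} if the factor has type $A$, $B$ or $C$. It is also of abelian type if the factor has type $D_m$ with $m\geq5$ and only one of its complex simple factors is active.

\begin{lemma}\label{lem:faltings}
Under the above assumptions the following hold.
\begin{enumerate}
\item The group $G$ acts trivially on every rational subvariation of $V$ which, after a Tate twist, has type $\{(1,0),(0,1)\}$.
\item No $\QQ$-simple factor of $G^{\ad}$ is of abelian type.
\item We have $\delta\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A polarisable integral variation with constant period map has finite monodromy. So if (1) or (2) fails, a finite \'etale cover of $Y_\CC$ has a non-constant map to a fine moduli space of polarised abelian varieties. In case (2) we use here that a connected Shimura variety of abelian type with neat level has a finite \'etale cover which maps finitely to such a moduli space. The map is algebraic by Borel's theorem.

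If $\delta=1$, the period map factors through an algebraic curve \cite{BBT}. The normalisation of this curve is hyperbolic, since it carries a variation with non-constant period map.

In each case we may assume that the source is $Y_\CC$, and spread the map out over a finitely generated $\OO_{K,S}$-algebra $A\subset\CC$. The target has finitely many $A$-points, by the theorems of Siegel and Faltings over finitely generated rings \cite{Lang,Fal84}. Thus $\Sigma$ lies in finitely many fibres, which contradicts its density.
\end{proof}

\section{Frobenius tori have large centralisers}\label{sec:LV}

We now turn the density of $\Sigma$ into an inequality. Let $\fh\subset\fg$ be the Lie algebra of a reductive subgroup, and let $\ft$ be a Cartan subalgebra of $\fh$ containing $E$. For an $\fh$-submodule $\fm\subset\fg$, write $\fm^{<0}$ for its part of negative degree and $\fm^\ft$ for its zero weight space. Put
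\[\chi(\fm)=\dim\fm^{<0}-\dim\fm^\ft.\]
This is additive in direct sums.

\begin{proposition}\label{prop:LV}
There is a pair $(\fh,\ft)$ as above such that, for every $\fh$-submodule $\fm\subset\fg$,
\begin{enumerate}
\item $\chi(\fm)<\delta$, and
\item if $\fm^\ft=0$, then $\fm$ lies in degrees $\geq-1$.
\end{enumerate}
\end{proposition}

The proof follows \cite[\S\S3, 9]{LV}. For (2) we use that Griffiths transversality makes some equations redundant, as it does for Hodge loci in \cite{BKU}.

\begin{proof}
We first choose a prime. By Faltings's finiteness lemma \cite[Lem.~2.3]{LV}, we may shrink $\Sigma$, keeping it dense, so that the representations $\mathrm H^n(X_{y,\bar K},\QQ_2)$ for $y\in\Sigma$ are all isomorphic. They then have the same Frobenius polynomials. By semisimplicity, the $\ell$-adic representations are therefore isomorphic for every $\ell$.

We use the following results of Serre \cite{Serre,LP}. The rank and the component group of the algebraic monodromy group of these representations do not depend on $\ell$. After enlarging $K$, this group is connected. Then, for a set of places of density one, the \emph{Frobenius torus} is a maximal torus. Here the Frobenius torus is the identity component of the algebraic group generated by the semisimple part of Frobenius. Fix such a place $\mathfrak p\notin S$ with $K_{\mathfrak p}=\QQ_p$ and $p>2$. Shrinking $\Sigma$ again, we assume that it lies in one residue disc $\Omega\subset Y(\ZZ_p)$.

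The Gauss--Manin connection identifies the de Rham cohomology of each fibre over $\Omega$ with the crystalline cohomology $D$ of the common reduction. The Hodge filtrations give a $p$-adic period map $\Phi_p$ from $\Omega$ to a flag variety of $D$. Let $\varphi$ be the crystalline Frobenius. Let $\TT\subset\GL(D)$ be its Frobenius torus, and let $Z^+$ be the centraliser of $\TT$ in $\GL(D)$. By the crystalline comparison theorem, the filtered $\varphi$-modules attached to the points of $\Sigma$ are isomorphic. Hence $\Phi_p(\Sigma)$ lies in a single $Z^+$-orbit $W^+$.

Next we pass to $\CC$. Let $I$ be the ideal of $\Phi_p^{-1}(\overline{W^+})$ in the Tate algebra of $\Omega$. Some minimal prime over $I$ vanishes on a Zariski dense subset of $\Sigma$; let $y$ be a point of this subset. A regular function which lies in the completion of $I$ at $y$ lies in that prime, by faithful flatness, and is therefore zero. This remains true after any extension of scalars, since membership of an ideal modulo a power of the maximal ideal is a linear condition.

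Fix an isomorphism $\bar\QQ_p\cong\CC$ over $K$, so that $D\otimes\CC=V_{y,\CC}$. The Taylor series of $\Phi_p$ at $y$ is defined over $K$, and it is also the Taylor series of the local complex period map $\Phi$. By the analytic Nullstellensatz, the germ of $\Phi^{-1}(W^+)$ at $y$ therefore has an irreducible component $C$ which is Zariski dense in $Y_\CC$.

We now define $\fh$. The functor $D_{\mathrm{cris}}$ at $\mathfrak p$ is a fibre functor on the Tannakian category generated by the $\Gal(\bar K/K)$-representation $\mathrm H^n(X_{y,\bar K},\QQ_p)$. Let $H\subset\GL(D)$ be its automorphism group. It is a form of the $p$-adic algebraic monodromy group, so it is connected and reductive. It contains $\varphi$, and the Hodge filtration $F$ at $y$ is split by a cocharacter of $H$. By \cite{KM}, the eigenvalues of $\varphi$ are those of the $\ell$-adic Frobenius at $\mathfrak p$. Thus $\TT$ is a maximal torus of $H$.

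The group $G$ is the pointwise stabiliser of its invariants in the tensor powers $V_y^{\otimes r}$. By the theorem of the fixed part \cite[4.1.1]{Del71}, these invariants form the image of the cohomology of a smooth compactification of the $r$-th fibre power of $\mathcal X_K$ over $Y_K$. This description is compatible with all comparison isomorphisms. Hence an isomorphism of fibre functors over $\CC$ identifies the triple $(V_{y,\CC},G_\CC,H_\CC)$ with its $p$-adic \'etale counterpart. In particular $H_\CC$ normalises $G_\CC$. Let $\fh$ and $\ft$ be the images of the Lie algebras of $H_\CC$ and $\TT_\CC$ in $\mathrm{Der}(\fg)=\fg$.

The map $\Phi$ takes values in $\check D=G(\CC)\cdot F$. Let $Z$ be the centraliser of $\TT$ in $G_\CC$, and put $W=Z\cdot F$. Then $W\subset W^+\cap\check D$. The subspace $\fg\subset\End(V_{y,\CC})$ has an $H$-stable complement, and the resulting decomposition respects both $F$ and $\TT$. It follows that $W$ and $W^+\cap\check D$ have the same tangent space at $F$. As $W$ is smooth, they agree near $F$. Thus $C$ is a component of the germ $\Phi^{-1}(W)$. Put
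\[\kappa=\dim\fg/(\fg^\ft+F^0\fg)=\codim_{\check D}W,\qquad
\epsilon=\dim\fg/(\fg^\ft+F^{-1}\fg).\]

We claim that $\codim_YC\leq\kappa-\epsilon$. By homogeneity, the conormal vectors to $W$ which annihilate the horizontal distribution form a subbundle of rank $\epsilon$. So we can choose local equations $g_1,\dots,g_\kappa$ for $W$ such that $dg_1,\dots,dg_\epsilon$ annihilate the horizontal distribution along $W$. Consider a holomorphic arc through $y$ on which $g_j\circ\Phi=0$ for $j>\epsilon$. By Griffiths transversality, the functions $g_j\circ\Phi$ for $j\leq\epsilon$ satisfy a homogeneous linear differential system on this arc. They vanish at $y$, so they vanish identically. Hence $\kappa-\epsilon$ equations cut out the germ $\Phi^{-1}(W)$ as a set, which proves the claim.

The Ax--Schanuel theorem \cite[Thm.~1.1]{BT} says that a component of $\Phi^{-1}(W)$ of codimension less than $\codim_{\check D}W$ is not Zariski dense. Therefore $\epsilon=0$ and $\codim_YC=\kappa$.

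As $C$ is Zariski dense, the map $\Phi$ has rank $\delta$ at a general point of $C$. Near such a point $C$ is a union of fibres of $\Phi$. It is not a single fibre, because the fibres of the period map are algebraic \cite{BBT}. Thus $\kappa<\delta$.

Every $\fh$-submodule $\fm$ is a direct summand of $\fg$, compatibly with $F$ and $\ft$. So $\chi(\fm)\leq\kappa$, which gives (1), and $\epsilon=0$ gives (2). Here we grade $\fg$ by an element of $\fh$ which splits $F$. This element is $G$-conjugate to $E$, and $H$-conjugate to an element of $\ft$. Assertions (1) and (2) only involve dimensions of weight spaces of $\fh$-modules, so after conjugating we may assume that $E\in\ft$.
\end{proof}

We shall also need to compare the action of $\ft$ on Galois conjugate constituents of $V$. Let $(\fh,\ft)$ be the pair just constructed.

\begin{proposition}\label{prop:conj}
Suppose that the non-trivial irreducible $G$-constituents of $V\otimes\bar\QQ$ form one orbit under $\Gal(\bar\QQ/\QQ)$. Then for any two of them, $T$ and $T'$, there is an automorphism of $\fg$ which preserves $\ft$ and carries the representation $\End(T)$ to $\End(T')$.
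\end{proposition}

\begin{proof}
We may prove this for the $p$-adic \'etale triple in the previous proof. Choose a place $\mathfrak q\notin S$, of residue characteristic $q\neq p$, at which the Frobenius torus of $X_y$ is maximal and $Y$ has a smooth compactification with relative normal crossings boundary. Let $Y_{\mathfrak q}$ be the reduction of $Y$.

Let $\ell\neq q$. By specialisation of the tame fundamental group, the geometric monodromy group of $R^n\pi_*\QQ_\ell$ on $Y_{\mathfrak q}$ is $G_{\QQ_\ell}$. The Frobenius at the reduction of $y$ lies in a connected group normalising $G_{\QQ_\ell}$. So we have a homomorphism $\pi_1(Y_{\mathfrak q})\to G^{\ad}(\QQ_\ell)$ with Zariski dense image. Given an embedding $\bar\QQ\subset\bar\QQ_\ell$, it turns representations of $G^{\ad}$ into lisse sheaves. The sheaves attached to the $\End(T)$ are exactly the sheaves $\End(\mathcal F)$, where $\mathcal F$ is an irreducible subquotient of $R^n\pi_*\bar\QQ_\ell$ of rank greater than one. Indeed, Frobenius preserves each $G$-isotypic component, so each such $\mathcal F$ is geometrically irreducible.

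Let $\mathcal E$ be the set of isomorphism classes of the $\End(T)$, and let $\mathcal E'$ be the set of $\bar\QQ$-valued Frobenius trace functions of the $\End(\mathcal F)$. We use the existence of companions \cite{Drinfeld}. On a smooth variety over a finite field, any Galois conjugate of the trace function of an irreducible lisse sheaf with determinant of finite order is the trace function of an irreducible lisse $\bar\QQ_{\ell'}$-sheaf, for every $\ell'\neq q$. This applies to a constant twist of each $\mathcal F$. The traces on $R^n\pi_*\QQ_\ell$ are rational and independent of $\ell$. Hence $\mathcal E'$ is stable under $\Gal(\bar\QQ/\QQ)$, and depends neither on $\ell$ nor on the embedding.

Each embedding $\bar\QQ\subset\bar\QQ_\ell$ gives a bijection $\mathcal E\to\mathcal E'$ which is equivariant for $\Gal(\bar\QQ_\ell/\QQ_\ell)$. By Chebotarev's theorem, the Galois sets $\mathcal E$ and $\mathcal E'$ have the same permutation character, and hence the same number of orbits. Thus $\mathcal E'$ is a single orbit.

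Now take $\ell=p$, and let $\sigma\in\Gal(\bar\QQ/\QQ)$ carry the trace function of $\End(T)$ to that of $\End(T')$. The members of $\mathcal E$ are jointly faithful representations of $G^{\ad}$. So taking $\sigma$-companions defines an automorphism of the Grothendieck semiring of $G^{\ad}$. By \cite{KLV}, every such automorphism is induced by an automorphism $\theta$ of the group.

Let $\gamma\in G^{\ad}$ be the semisimple part of the Frobenius at the reduction of $y$. Conjugate it into a split maximal torus of the split $\QQ$-form, where it has algebraic coordinates. Comparing irreducible characters shows that $\theta(\gamma)$ is conjugate to $\sigma(\gamma)$. The coordinates of $\gamma$ and $\sigma(\gamma)$ satisfy the same multiplicative relations, so these elements generate the same algebraic group. By the choice of $\mathfrak q$, the Lie algebra of this group is conjugate to $\ft$. After composing $\theta$ with an inner automorphism, we may therefore assume that it preserves $\ft$.
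\end{proof}

\begin{remark}
Semisimplicity was used in this section to make the Galois representations themselves isomorphic, and to make $H$ reductive. Without it, the period points are no longer confined to one orbit of the centraliser, and the counts below do not suffice.
\end{remark}

\section{Counting weights}\label{sec:weights}

This section is pure representation theory. Let $\fh$ be the Lie algebra of a connected complex reductive group, with Cartan subalgebra $\ft$. Let $E\in\ft$ be a rational cocharacter which is integral on the roots. All $\fh$-modules are algebraic, and $\chi$ is defined as in \S\ref{sec:LV}.

The \emph{degrees} of a module are the eigenvalues of $E$. Its \emph{width} is the difference between the highest and the lowest degree. Its \emph{type} lists the multiplicities of the degrees, from the highest downwards in steps of one.

The \emph{mean} of an irreducible module is the average of its degrees. Its weights differ by sums of roots, so the mean is also the average of $E$ over the Weyl orbit of any one weight. In particular, irreducible modules with different means have no weight in common.

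\begin{lemma}\label{lem:weights}
Let $A$ be an irreducible $\fh$-module whose highest degree has multiplicity one, and let $\lambda$ be the weight of that degree.
\begin{enumerate}
\item The weights of degree $\lambda(E)-1$ have multiplicity one.
\item If $A$ has at most two degrees, then every weight is Weyl conjugate to $\lambda$.
\item If $A$ has width at most two, then every weight has multiplicity one.
\item If $A$ has type $(1,b,1)$, then at most one weight is not Weyl conjugate to $\lambda$. Such a weight has the middle degree.
\end{enumerate}
\end{lemma}

\begin{proof}
The top line is stable under $\fh^{\geq0}$, so the next degree is obtained from it by applying $\fh^{-1}$. Distinct roots give distinct weights, which proves (1).

If $\dim A>1$, then the mean exceeds the lowest degree. So every Weyl orbit of weights contains a weight whose degree is not the lowest. This proves (2), and (3) follows using (1).

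For (4), an orbit which avoids $\lambda$ has degrees at most the mean, so $E$ is constant on it. Its weights therefore vanish on the coroots of every simple factor of $\fh$ in which $E$ is non-zero. The other simple factors preserve the top line, and so act trivially on $A$. Hence the orbit is a single Weyl-invariant weight. Two such weights which differ by a sum of roots are equal.
\end{proof}

Suppose that $U$ is a symplectic or orthogonal $\fh$-module whose highest degree has multiplicity one. Let $A$ be the irreducible summand containing the highest degree. Then $A$ and $A^*$ each occur once in $U$, and $A^*$ contains the lowest degree. So there is an orthogonal decomposition
\begin{equation}\label{eqn:split}
U=U_0\oplus U_1,\qquad U_0=A\quad\text{or}\quad U_0=A\oplus A^*,
\end{equation}
according as $A$ is self-dual or not.

\begin{proposition}\label{prop:sp3}
If $U$ is symplectic of type $(1,b,b,1)$, then $\mathfrak{sp}(U)$ has a submodule with $\chi\geq b$.
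\end{proposition}

\begin{proof}
Let $U_0$ and $U_1$ have types $(1,b_0,b_0,1)$ and $(b_1,b_1)$. Let $r$ be the largest multiplicity in $U_0$ of a weight of degree $\pm1/2$, with $r=0$ if $b_0=0$. We claim that
\begin{equation}\label{eqn:r}
2r\leq b_0+1.
\end{equation}
This is clear if $r\leq1$, which holds for $U_0=A$ by Lemma \ref{lem:weights}(1). If $U_0=A\oplus A^*$, then $A$ has type $(1,b',c')$ with $b'+c'=b_0$, and $r\leq2$ by Lemma \ref{lem:weights}(3). If $r=2$, then $A$ and $A^*$ share a weight, so both have mean zero. This gives $c'=b'+3$, hence $b_0\geq3$, and \eqref{eqn:r} follows.

We have $\mathfrak{sp}(U)=\Sym^2U$. Counting dimensions and using \eqref{eqn:r}, we find that
\begin{align*}
\chi(\Sym^2U_0)&\geq\Big(1+2b_0+\frac{b_0(b_0+1)}2\Big)-(1+rb_0)\geq2b_0,\\
\chi(U_0\otimes U_1)&\geq(b_0+2)b_1-2rb_1\geq b_1.
\end{align*}
The sum of these two submodules has $\chi\geq b_0+b_1=b$.
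\end{proof}

Call a weight $\alpha$ of a self-dual module $U$ \emph{free} if it has multiplicity one, and some element of $\ft$ takes the value $1$ on $\alpha$ and $0$ on all weights other than $\pm\alpha$. This notion depends only on the action of $\ft$.

\begin{proposition}\label{prop:selfdual}
\begin{enumerate}
\item If $U$ is symplectic of type $(1,b,1)$, then $\mathfrak{sp}(U)$ has a submodule with $\chi\geq b/2$.
\item Let $U$ be orthogonal of dimension $2m$, with no zero weight and with $2k$ free weights.
\begin{enumerate}
\item If $U$ has type $(1,2m-2,1)$, then $k\geq1$ and $\mathfrak{so}(U)$ has a submodule with $\chi\geq2m-2-k$.
\item If $U$ has type $(m,m)$, then $\mathfrak{so}(U)$ has a submodule with $\chi=k(2m-k-3)/2$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
In cases (1) and (2a), we claim that every weight of $U_0$ is Weyl conjugate to $\pm\lambda$. If $U_0=A\oplus A^*$, this is Lemma \ref{lem:weights}(2). If $U_0=A$, the exceptional weight in Lemma \ref{lem:weights}(4) would equal its own negative. It would thus be a zero weight of multiplicity one. This is impossible in a symplectic module, and is excluded by hypothesis in (2a).

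The element $E$ shows that $\lambda$ is free, so all weights of $U_0$ are free. Put $\dim U_0=2k_0$. In case (1) we get
\[\chi(\Sym^2U_0\oplus U_0\otimes U_1)=(b+1)-k_0\geq b/2.\]
In case (2a) we have $1\leq k_0\leq k$ and $\chi(\wedge^2U_0\oplus U_0\otimes U_1)=2m-2-k_0$.

For (2b), we first show that the sum $U'$ of the free weight spaces is a submodule. Let $\alpha$ be free, and suppose that a root string through $\alpha$ has at least three weights. Evaluate the element of $\ft$ from the definition of freeness on three consecutive weights which include $\alpha$. The values form an arithmetic progression in $\{0,\pm1\}$ in which $1$ occurs once. So the three weights are $\alpha,0,-\alpha$, which is excluded. Hence every root string through $\alpha$ consists of $\alpha$ and at most one Weyl conjugate of $\alpha$, which is again free. Thus $U'$ is a submodule. If $U''$ is its orthogonal complement, then
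\[\chi(\wedge^2U'\oplus U'\otimes U'')=\binom k2+k(m-k)-k=\frac{k(2m-k-3)}2.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:sl}
\begin{enumerate}
\item Let $U$ have type $(1,b,c)$ with $b,c\geq1$. Suppose that every submodule of $\mathfrak{sl}(U)$ has $\chi<b$, and that those without zero weight lie in degrees $\geq-1$. Then $c=1$, the module $U$ has a unique weight of maximal multiplicity $s+1$, and $\mathfrak{sl}(U)$ has a submodule with $\chi\geq b-s$.
\item Let $U$ have type $(b,c)$ with $b,c\geq1$, and a unique weight of maximal multiplicity $s+1$. Then $\mathfrak{sl}(U)$ has a submodule with $\chi\geq s+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), write $U=A\oplus U_1$, where $A$ is irreducible of type $(1,b_0,c_0)$ and $U_1$ has type $(0,b_1,c_1)$. The weights of $A$ have multiplicity one. Let $s$ be the number of weights of $U_1$, counted with multiplicity, which occur in $A$. No such weight is Weyl conjugate to $\lambda$. The submodule
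\[\fm=\mathfrak{sl}(A)\oplus\Hom(A,U_1)\oplus\Hom(U_1,A)\]
satisfies
\begin{equation}\label{eqn:sl}
\chi(\fm)=b_0c_0+(1+c_0)b_1+(1+b_0)c_1-2s.
\end{equation}

If $b_0c_0=0$, then $s=0$ by Lemma \ref{lem:weights}(2), and $\chi(\fm)\geq b_0c+b_1\geq b$. If $b_0\geq1$ and $c_0\geq2$, then $s\leq b_1+c_1$ again gives $\chi(\fm)\geq b$. Hence $b_0\geq1$ and $c_0=1$.

Suppose that $c_1>0$. An irreducible summand $A'\subset U_1$ which meets the lowest degree has smaller mean than $A$. So $\Hom(A,A')$ has no zero weight. It has a non-zero part of degree $-2$, contrary to our hypothesis. Thus $c_1=0$ and $c=1$.

Now \eqref{eqn:sl} reads $\chi(\fm)=b+b_1-2s$. This is at least $b-s$, because $s\leq b_1$. It is less than $b$, so $2s>b_1$. By Lemma \ref{lem:weights}(4), the modules $A$ and $U_1$ share only one weight. Its multiplicity in $U$ is $s+1$, while every other weight has multiplicity at most $\max(1,b_1-s)\leq s$.

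For (2), the given weight $\alpha$ is Weyl invariant by uniqueness. So the irreducible summands containing it have mean $\alpha(E)$. Let $U'$ be the sum of all irreducible summands with this mean, and let $U''$ be the sum of the others. Then $\dim U'\geq s+1$, and $U'$ and $U''$ share no weight. As $\alpha(E)$ is one of the two degrees of $U$, the module $U'$ lies entirely in that degree. Hence one of $\Hom(U',U'')$ and $\Hom(U'',U')$ has $\chi\geq\dim U'$.
\end{proof}

\section{Monodromy of Calabi--Yau type}\label{sec:main}

\subsection{The possible representations}
The following list is a special case of the classification of Hodge representations of Calabi--Yau type \cite{FL,HR,Han}. We recall the short derivation.

\begin{lemma}\label{lem:list}
Let $\fg_1$ be a simple Lie algebra with a grading satisfying \eqref{eqn:robles}. Let $T$ be a non-trivial irreducible $\fg_1$-module whose highest degree has multiplicity one. If $T$ has width one, then $\fg_1=\mathfrak{sl}(T)$. If $T$ has width two, or is symplectic of width three, then one of the following holds.
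\begin{enumerate}
\item[(a)] $\fg_1$ has type $A$, $B$ or $C$, and lies in degrees $-1,0,1$.
\item[(b)] $\fg_1=\mathfrak{sp}(T)$, and $T$ has type $(1,b,1)$ or $(1,b,b,1)$.
\item[(c)] $\fg_1=\mathfrak{sl}(T)$, and $T$ has type $(1,b,c)$ with $b,c\geq1$.
\item[(d)] $\fg_1$ has type $D_m$ with $m\geq4$, and lies in degrees $-1,0,1$. Either $T$ is the vector representation, of type $(1,2m-2,1)$, or $m\in\{5,6\}$ and $T$ is a half-spin representation, of type $(1,10,5)$ or $(1,15,15,1)$.
\item[(e)] $\fg_1$ has type $E_6$ or $E_7$, and $T$ has type $(1,16,10)$ or $(1,27,27,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ index the simple roots of degree one. The top line is stable under $\fg_1^0$, so the highest weight has the form $\sum_{i\in I}n_i\omega_i$. The width is $\sum_{i,j\in I}n_ic_{ij}$, where $c_{ij}$ is the coefficient of $\alpha_j$ in $\omega_i-w_0\omega_i$. These coefficients are positive integers. From the tables of fundamental weights, up to diagram automorphisms:
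\begin{itemize}
\item $c_{ii}=1$ only for the standard representation in type $A$;
\item $c_{ii}=2$ only for $\wedge^2$ in type $A$, the vector representations in types $B$, $C$, $D$, the half-spin representation of $D_5$, and the minuscule representation of $E_6$;
\item $c_{ii}=3$ only for $\wedge^3$ in type $A$, the weight $\omega_3$ of $B_3$ or $C_3$, the half-spin representations of $D_6$ and $D_7$, and the minuscule representation of $E_7$.
\end{itemize}
If $|I|=1$, this gives the cases with $n_ic_{ii}\leq3$, and we discard those of width three which are not symplectic. If $|I|\geq2$, then the highest weight is fundamental and $c_{ii}$ is smaller than the width. In width two this gives (c). In width three it gives (b), since the only symplectic fundamental representations with $c_{ii}\leq2$ are the standard ones.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that the period map is non-constant on some component of the closure of $\Sigma$. This component has dense rational points, so it is geometrically irreducible. Let $Y$ be a projective resolution of it, spread out after enlarging $S$. As $Y\to B$ is proper, a dense set of integral points lifts to $Y$. We are thus in the situation of \S\ref{sec:setup}, and we use its notation.

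Write $V_\CC=\bigoplus T'\otimes M_{T'}$, where $T'$ runs over the irreducible $G$-constituents. The Hodge grading is the tensor product of the grading of $T'$ by $E$ and a grading of $M_{T'}$. Let $T$ be the constituent whose isotypic component contains $V^{3,0}$. The highest degrees of $T$ and of $M_T$ have multiplicity one, and $V^{0,3}$ lies in the isotypic component of $T^*$. We deduce the following.
\begin{itemize}
\item Every constituent other than $T$ and $T^*$ has width at most one.
\item If $T$ has width three, then it is symplectic and $\dim M_T=1$.
\item If $T$ has width two, then $\dim M_T=2$ if $T$ is self-dual, and $\dim M_T=1$ otherwise.
\end{itemize}

The $\QQ$-isotypic components of $V$ are subvariations, and $T^*$ is the complex conjugate of $T$. So Lemma \ref{lem:faltings}(1) shows that every non-trivial constituent is a Galois conjugate of $T$. In particular $T$ is non-trivial, all non-trivial constituents have the same multiplicity, and Proposition \ref{prop:conj} applies.

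Decompose $T$ as a tensor product over the simple factors of $\fg$ which act on it. Each tensor factor has a one-dimensional highest degree, and hence positive width. We claim that no tensor factor has width one.

Suppose that one does. It is the standard representation of a factor $\mathfrak{sl}_m$. For every Galois conjugate of this factor, the standard representation or its dual is a tensor factor of a conjugate of $T$. It can have width greater than one only if it is a second tensor factor of $T$ or $T^*$. In that case $T$ has width three and is self-dual, so $m=2$. But the standard representation of $\mathfrak{sl}_2$ has width at most one, by \eqref{eqn:robles}. Hence all these conjugate factors lie in degrees $-1,0,1$. They form a $\QQ$-simple factor of abelian type, contradicting Lemma \ref{lem:faltings}(2).

It follows that a single simple factor $\fg_1$ acts on $T$, that $T$ has width two or three, and that $G^{\ad}$ is $\QQ$-simple. Every other simple factor acts faithfully on a constituent of width at most one, so it lies in degrees $-1,0,1$. Non-zero elements of $\fa$ are non-zero on $V^{3,0}$. Hence $\fa$ projects injectively to $\fg_1^{-1}$, and
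\begin{equation}\label{eqn:delta}
\delta\leq b,\qquad\text{where $T$ has type }(1,b,\dots).
\end{equation}

Let $(\fh,\ft)$ be as in \S\ref{sec:LV}. We obtain a contradiction in each case of Lemma \ref{lem:list}. The Yukawa rank of $v\in\fa$ is a sum of contributions from the constituents, and those of inactive factors contribute zero. If $T$ has width two and is not self-dual, then $T\oplus T^*$ contributes twice the rank of $v$ from the middle to the lowest degree of $T$.

\subsubsection*{Case (a)}
The group $G^{\ad}$ is of abelian type, contradicting Lemma \ref{lem:faltings}(2).

\subsubsection*{Case (b)}
For type $(1,b,b,1)$, Proposition \ref{prop:sp3} and \eqref{eqn:delta} contradict Proposition \ref{prop:LV}(1). For type $(1,b,1)$, the bracket $\fg_1^{-1}\times\fg_1^{-1}\to\fg_1^{-2}$ is a symplectic form on a space of dimension $b$. As $\fa$ is abelian, we have $\delta\leq b/2$. Proposition \ref{prop:selfdual}(1) now gives the same contradiction.

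\subsubsection*{Case (c)}
By Proposition \ref{prop:LV} and \eqref{eqn:delta}, we may apply Proposition \ref{prop:sl}(1) to $T$. So $c=1$, the module $T$ has a unique weight of maximal multiplicity $s+1$, and $\fg_1$ has a submodule with $\chi\geq b-s$.

As $c=1$, the contribution of $T\oplus T^*$ to the Yukawa rank is at most $2$. Hence there is a second active factor $\fg_2=\mathfrak{sl}(T')$, where $T'$ has width one. By Proposition \ref{prop:conj}, the module $T'$ also has a unique $\ft$-weight of maximal multiplicity $s+1$. Proposition \ref{prop:sl}(2) gives a submodule of $\fg_2$ with $\chi\geq s+1$. The sum of the two submodules has $\chi>b\geq\delta$, contradicting Proposition \ref{prop:LV}(1).

\subsubsection*{Case (d)}
Let $t$ be the number of active factors. We first note that a vector representation $T$ occurs with multiplicity two, and that its isotypic component contributes at most $2$ to the Yukawa rank. If $m=4$, each active factor has at most two constituents of width one. These have type $(4,4)$ and multiplicity two.

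Suppose that $t=1$. If $m\geq5$, then $G^{\ad}$ is of abelian type. If $m=4$, then every Yukawa rank is at most $2+8+8=18$. Both are impossible, so $t\geq2$.

Let $\fg_1,\dots,\fg_t$ be the active factors, and let $U^{(i)}$ be the vector representation of $\fg_i$. When $m=4$, we take $U^{(1)}=T$ and take each $U^{(i)}$ to be a conjugate of $T$. If $T$ is the vector representation, then $U^{(1)}$ has type $(1,2m-2,1)$ and the others have type $(m,m)$. If $T$ is a half-spin representation, then these two types are interchanged.

By Proposition \ref{prop:conj}, the $U^{(i)}$ have the same weights up to automorphisms of $\ft$. One of them has type $(m,m)$, so none has a zero weight. They all have the same number $2k$ of free weights, and $1\leq k\leq m$ by Proposition \ref{prop:selfdual}(2). That proposition gives a submodule with $\chi\geq m-2$ in each $\fg_i$. It also gives a submodule of $\fg_1\oplus\fg_2$ with
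\begin{equation}\label{eqn:D}
\chi\geq2m-2+\frac{k(2m-k-5)}2.
\end{equation}
If $m\geq5$ and $T$ is the vector representation, then this is at least $2m-2\geq\delta$, contradicting Proposition \ref{prop:LV}(1).

In the remaining cases $m=4,5,6$, and $b=6,10,15$ respectively. The right-hand side of \eqref{eqn:D} is at least $4,8,13$. If $t\geq3$, we add the submodule of $\fg_3$ and obtain $\chi\geq6,11,17$. This is again at least $\delta$. Hence $t=2$, and Proposition \ref{prop:LV}(1) gives $\delta>4$. Any two homogeneous polynomials of positive degree therefore have a common non-zero root $v\in\fa$. We use this to lower the Yukawa rank, recalling that Clifford multiplication by an isotropic vector has at most half the maximal rank.
\begin{itemize}
\item Let $m=4$. Take $v$ isotropic in both $\fg_1^{-1}$ and $\fg_2^{-1}$. There are at most four constituents of type $(4,4)$. Each has multiplicity two, and $v$ has rank at most $2$ on each. The Yukawa rank is at most $2+4\cdot2\cdot2=18$.
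\item Let $m=5$. Take $v$ isotropic in $\fg_2^{-1}$. Then $T\oplus T^*$ contributes at most $2\cdot5$. The two half-spin representations of $\fg_2$ have type $(8,8)$, and contribute at most $4$ each. The total is at most $18$.
\item Let $m=6$. The second half-spin representation of $\fg_1$ has width two, so it is not a constituent. Thus each factor has only one constituent. On $T$, the Yukawa map is the Hessian at $v$ of the Pfaffian on $\fg_1^{-1}=\wedge^2\CC^6$. This has rank at most $10$ where the Pfaffian vanishes. Take such a $v$ which is also isotropic in $\fg_2^{-1}$. The constituent of $\fg_2$ has type $(16,16)$, and contributes at most $8$. The total is at most $18$.
\end{itemize}
In each case this contradicts the hypothesis of the theorem.

\subsubsection*{Case (e)}
A non-zero grading gives these representations width at least two, so $\fg_1$ is the only active factor.

For $E_6$, the map $v\colon\CC^{16}\to\CC^{10}$ is the differential at $v$ of the equivariant quadratic map from half-spinors to vectors. That map takes values in the isotropic cone, which has dimension $9$. Hence the Yukawa rank is at most $2\cdot9=18$.

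For $E_7$, the Yukawa map is the Hessian at $v$ of the cubic norm on the Albert algebra $\fg_1^{-1}$. By Lemma \ref{lem:faltings}(3), some non-zero $v\in\fa$ has norm zero. Such an element lies in the closure of the orbit of $\mathrm{diag}(1,1,0)$, where the Hessian has rank $2+8+8=18$.

This contradiction completes the proof. \qed

\section{Hypersurfaces with good reduction}\label{sec:hyp}

We now check the hypotheses of Theorem \ref{thm:main} for hypersurfaces. Let
\[(d,N)\in\{(3,9),\ (4,6),\ (5,5),\ (8,4)\}.\]
These are the solutions of $N(d-2)=3d$. Let $f\in\CC[x_1,\dots,x_N]$ be a form of degree $d$ defining a smooth hypersurface. Its Jacobian ring $R=\CC[x_1,\dots,x_N]/(\partial f/\partial x_i)$ is Gorenstein with socle in degree $3d$.

If $d$ is odd, let $X_f$ be the hypersurface $f=0$. If $d$ is even, let $X_f$ be the double cover $z^2=f$ of $\PP^{N-1}$. In both cases $X_f$ has odd dimension. By Griffiths's residue calculus and its weighted version \cite[\S4]{Dolgachev}, the non-zero Hodge pieces of its middle cohomology are $R_0$, $R_d$, $R_{2d}$ and $R_{3d}$. The first-order deformation of $f$ with class $v\in R_d$ acts on them by multiplication by $v$, up to non-zero constants.

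We bound the rank of this action through the Hilbert function of a Gorenstein quotient of $R$, as is usual in Noether--Lefschetz theory (cf.~\cite{Otw}).

\begin{lemma}\label{lem:rank}
Let $v\in R_d$ be non-zero. Then $v\colon R_d\to R_{2d}$ has rank at least $20$, $19$, $24$, $29$ for $d=3,4,5,8$ respectively.
\end{lemma}

\begin{proof}
Put $A=R/\mathrm{Ann}(v)$. The rank in question is $\dim A_d$, and $A_{2d}\neq0$ by duality. The Eisenbud--Green--Harris theorem \cite{EGH} states that, in characteristic zero, a homogeneous ideal containing a regular sequence of degrees $e_i\geq2$ has the Hilbert function of a monomial ideal containing the powers $x_i^{e_i}$. We apply it to the ideal of $A$, which contains the $N$ partial derivatives of $f$.

Some monomial $\prod x_i^{a_i}$ of degree $2d$ lies outside the resulting monomial ideal. It has $a_i\leq d-2$, and all its divisors lie outside the ideal too. So $\dim A_d$ is at least the coefficient of $u^d$ in $\prod P_{a_i}$, where $P_a=1+u+\dots+u^a$. For $a\geq a'\geq1$ we have
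\[P_aP_{a'}-P_{a+1}P_{a'-1}=u^{a'}+\dots+u^a.\]
Hence the coefficient is smallest when as many $a_i$ as possible equal $d-2$. The corresponding products are $P_1^6$, $P_2^4$, $P_3^3P_1$ and $P_6^2P_4$. Their middle coefficients are $20$, $19$, $24$ and $29$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:quintic} and \ref{thm:even}]
Enlarge $S$ so that $\OO_{K,S}$ is a principal ideal domain in which $2d$ is invertible. The local smooth models of a hypersurface with good reduction outside $S$ are given by lattices, almost all of which can be taken to be standard. These glue to a free $\OO_{K,S}$-module. So the hypersurface is defined by a form which is smooth over $\OO_{K,S}$.

First let $(d,N)$ be one of the four pairs above, with $N=n+2$. Let $B$ be the scheme of smooth forms over $\OO_{K,S}$, and let $\mathcal X\to B$ be the family of the $X_f$. By Lemma \ref{lem:rank}, Theorem \ref{thm:main} applies. The kernel of the differential of the period map at $f$ is the tangent space to the $\GL_N$-orbit of $f$. So each component of the closure of $\Sigma$ maps to a point of the coarse moduli space. Our hypersurfaces therefore fall into finitely many linear isomorphism classes over $\bar K$.

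It remains to bound the twists, which we do as in \cite{JL1}. The stack of smooth hypersurfaces is separated and Deligne--Mumford over $\ZZ$; see \cite{Benoist} and \cite[\S3.1]{JL2}. So the scheme of linear isomorphisms between two smooth hypersurfaces over $\OO_{K,S}$ is finite and unramified. Hence the hypersurfaces in a given geometric class become isomorphic over extensions of $K$ of bounded degree which are unramified outside $S$. By Hermite's theorem, one finite Galois extension $L/K$ suffices. They are then classified by a subset of the first cohomology set of $\Gal(L/K)$ with values in a finite group, and this set is finite. This proves Theorem \ref{thm:quintic}, and Theorem \ref{thm:even} for $e=2$.

Finally, let $X\colon f=0$ be a quintic surface or a cubic sixfold as in Theorem \ref{thm:even}. The cyclic cover $z^d=f$ is a quintic threefold or a cubic sevenfold, with good reduction outside $S$ and semisimple cohomology. By Theorem \ref{thm:quintic}, there are finitely many possibilities for it. The hypersurface $X$ is its section by a $K$-rational hyperplane which is fixed pointwise by a non-trivial geometric linear automorphism. The group of such automorphisms is finite, so there are finitely many possibilities for $X$.
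\end{proof}

\end{document}
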